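\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\He{\mathbb{H}}
\def\I{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\Re{\mathrm{Re}}
\def\Im{\mathrm{Im}}
\def\tr{\mathrm{tr}}
\def\ve{\varepsilon}
\def\vp{\varphi}

\begin{document}

\title[The CR $\sigma_2$-Yamabe problem]{The $\sigma_2$-Yamabe problem on CR three-manifolds of negative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this work, we solve the CR counterpart of the $\sigma_2$-Yamabe problem in the negative cone. We show that a closed strictly pseudoconvex CR three-manifold has a smooth contact form with $R<0$ and $R^2-4|A|^2=1$, necessarily unique, if and only if it has one with $R<-2|A|$. For embeddable pseudo-Einstein manifolds, we prove that this is the case whenever the CR Yamabe constant is negative and the total $Q'$-curvature is positive.
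\end{abstract}

\maketitle

\section{Introduction}

Roughly speaking, CR geometry in dimension three runs parallel to conformal geometry in dimension four. On the conformal side, a basic quantity is $\sigma_2$, the second elementary symmetric function of the Schouten tensor, whose integral is a conformal invariant. On a closed strictly pseudoconvex CR three-manifold $M$ with contact form $\theta$, its role is played by $R^2-4|A|^2$, where $R$ is the Webster scalar curvature and $A$ is the pseudohermitian torsion. Indeed, the integral
\[
\I(\theta)=\int_M\left(R^2-4|A|^2\right)\theta\wedge d\theta
\]
has the same value for all pseudo-Einstein contact forms. This value is the total $Q'$-curvature of Case-Yang \cite{CY} and Hirachi \cite{Hi}, a multiple of the Burns-Epstein invariant \cite{BE}. The CR $\sigma_2$-Yamabe problem in the negative cone asks for a contact form satisfying
\begin{equation}\label{main-eq}
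R^2-4|A|^2=F,\qquad R<0,
\end{equation}
where $F=1$ or, more generally, $F$ is a given positive function.

In the Riemannian setting, Chang-Gursky-Yang \cite{CGY1,CGY2} proved that a closed four-manifold with positive Yamabe constant and $\int\sigma_2>0$ has a conformal metric with $\sigma_2$ a positive constant, see also \cite{GV1}. The negative cone was studied by Gursky-Viaclovsky \cite{GV2}. They solved the equation for a family of modified Schouten tensors, but their second order estimate breaks down at the Schouten tensor itself. The difficulty is a real one: Li-Nguyen \cite{LN} showed that the solutions of the corresponding Loewner-Nirenberg problem on annuli are not differentiable.

Much less is known in the CR setting. Fully nonlinear CR invariant equations were introduced on the Heisenberg group by Li-Monticelli \cite{LM}. Barbosa-Carneiro-Montenegro \cite{BCM} proposed a $k$-Yamabe problem which does not involve the torsion, and so is semilinear in dimension three. As far as we know, the solvability of \eqref{main-eq} has remained open. The equation is concave in the horizontal Hessian, with ellipticity ratio at most $3$. However, the Harnack inequality of Guti\'errez-Tournier \cite{GT} requires a smaller ratio, and the subelliptic Cordes estimate, which goes back to Domokos-Manfredi \cite{DM}, degenerates exactly at the ratio $3$.

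Throughout, $M$ is a closed connected strictly pseudoconvex CR three-manifold, and contact forms are smooth with positive Levi form.

\begin{defn}
We say a contact form is admissible if $R<-2|A|$ on $M$.
\end{defn}

Every solution of \eqref{main-eq} is admissible. Our first result says that there is no other obstruction. It does not require $M$ to be embeddable.

\begin{thm}\label{main1}
The following are equivalent:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $M$ has an admissible contact form.
\item For every positive $F\in C^\infty(M)$, there is a unique contact form solving \eqref{main-eq}.
\item There is a contact form solving \eqref{main-eq} with $F=1$.
\end{enumerate}
\end{thm}

For instance, (1) holds for the circle bundle of a negative line bundle with constant curvature over a closed hyperbolic surface, and hence for all small deformations of its CR structure. Our second result replaces the pointwise condition by two global CR invariants. It is the analogue of the Chang-Gursky-Yang theorem for the negative sign.

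\begin{thm}\label{main2}
Suppose that $M$ is embeddable and has a pseudo-Einstein contact form. If the CR Yamabe constant is negative and the total $Q'$-curvature is positive, then the conditions in Theorem \ref{main1} hold. In particular, $M$ has a unique contact form with $R<0$ and $R^2-4|A|^2=1$.
\end{thm}

Let us explain how the borderline ellipticity is handled. As in \cite{GV1,GV2}, we deform the equation to a semilinear one, and as in \cite{GV1} the integral invariant controls the scale of the solution. A Bernstein argument bounds the horizontal gradient together with the Reeb derivative. The latter has weight two, the same as the horizontal Hessian. So where the Hessian oscillates a lot, the solution is close to a solution of a planar equation. Where the Hessian is large but oscillates little, the equation is close to a linear one, as in the linearization at infinity of Chipot-Evans \cite{CE}. These two observations bound the Hessian of entire solutions on the Heisenberg group. The Cordes condition then becomes strict and gives a Liouville theorem, from which the $C^{2,\alpha}$ estimate follows by the scaling method of Simon \cite{Si}.

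\begin{rem}
We do not treat the equation $R^2-4|A|^2=1$ with $R>0$. There the maximum principle gives no $C^0$ estimate, and bubbling has to be analysed.
\end{rem}

Here is the plan of the paper. Section \ref{Sec-prelim} contains the preliminaries. In Section \ref{Sec-C1}, we will establish the zeroth and first order estimates. In Section \ref{Sec-Liouville}, we will prove the Liouville theorem, which is used in Section \ref{Sec-C2} to obtain the second order estimate. In Section \ref{Sec-proof}, we will prove Theorems \ref{main1} and \ref{main2}.

\section{Preliminaries}\label{Sec-prelim}

In this section, we will fix the notation, recall the linear theory and introduce the deformed equation.

\subsection{Basic operators and formulas}
We follow the conventions of Lee \cite{Lee}. Let $T$ be the Reeb field of $\theta$. Let $e_1,e_2=Je_1$ be a local frame of $\ker\theta$ with $d\theta(e_1,e_2)=1$, and put $Z=(e_1-ie_2)/\sqrt2$ and $A=A(Z,Z)$. Subscripts denote Tanaka-Webster derivatives, with $i,j,k\in\{1,2\}$ and $0$ standing for $T$. We write $\nabla u=(u_i)$, $\nabla^2u=(u_{ij})$ and $\Delta u=u_{11}+u_{22}$. For a real $2\times2$ matrix $B$, define
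\[
SB=\tfrac12(B_{11}-B_{22})-\tfrac i2(B_{12}+B_{21}),
\]
and put $Su=S(\nabla^2u)$. If $B$ is symmetric and $B\geq0$, then $|SB|\leq\frac12\tr B$. Hence for $\zeta\in\C$ with $|\zeta|\leq1$,
\begin{equation}\label{ellipticity}
\tr B-\Re(\zeta SB)=a^{ij}B_{ij},\qquad \tfrac12I\leq(a^{ij})\leq\tfrac32I,
\end{equation}
with $(a^{ij})$ symmetric. The commutation formulas give
\begin{equation}\label{commute}
\begin{split}
&u_{12}-u_{21}=u_0,\qquad u_{i0}-u_{0i}=O(|\nabla u|),\\
&u_{ijk}-u_{kij}=O(|\nabla u_0|+|\nabla u|),\qquad
u_{ij0}-u_{0ij}=O(|\nabla^2u|+|\nabla u|).
\end{split}
\end{equation}
In particular,
\begin{equation}\label{hess-norm}
|\nabla^2u|^2=2|Su|^2+\tfrac12(\Delta u)^2+\tfrac12u_0^2.
\end{equation}
Integrating by parts, one has the Bochner formula
\begin{equation}\label{Bochner}
\int|Su|^2=\int\Big(\tfrac14(\Delta u)^2+\tfrac34u_0^2-\tfrac12R|\nabla u|^2+\Re\big(iA(\bar Zu)^2\big)\Big),
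\end{equation}
where the volume form is $\theta\wedge d\theta$. For $\hat\theta=e^u\theta$, the transformation laws are
\begin{equation}\label{conformal}
e^u\hat R=R-2\Delta u-|\nabla u|^2,\qquad e^u|\hat A|=|W|,\qquad W=Su-(Zu)^2-iA.
\end{equation}

\subsection{Total $Q'$-curvature}
Recall that $\theta$ is pseudo-Einstein if $ZR=i\nabla_{\bar Z}A$. The CR Paneitz operator $P$ has the quadratic form
\[
\int uPu=\int\Big((\Delta u)^2-u_0^2-4\Re\big(iA(\bar Zu)^2\big)\Big).
\]
Takeuchi \cite{Ta} proved that this form is nonnegative when $M$ is embeddable.

\begin{lma}\label{Qprime}
If $M$ is embeddable and $\theta$ is pseudo-Einstein, then $\I(\hat\theta)\geq\I(\theta)$ for every contact form $\hat\theta$.
\end{lma}

\begin{proof}
It suffices to have the identity $\I(e^u\theta)=\I(\theta)+3\int uPu$, which is due to Case-Yang \cite{CY}. To check it, expand $(R-2\Delta u-|\nabla u|^2)^2-4|W|^2$ in powers of $u$. The quartic terms cancel, and the cubic terms equal $2\,\mathrm{div}(|\nabla u|^2\nabla u)$. The linear terms $-4R\Delta u-8\Re(i\bar ASu)$ have zero integral because $\theta$ is pseudo-Einstein. The quadratic terms are
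\[
4(\Delta u)^2-4|Su|^2-2R|\nabla u|^2-8\Re\big(iA(\bar Zu)^2\big),
\]
and their integral is $3\int uPu$ by \eqref{Bochner}.
\end{proof}

\subsection{Linear theory}
Let $\He$ be the Heisenberg group, with coordinates $(x,y,s)$, contact form $ds+\frac12(x\,dy-y\,dx)$ and left-invariant fields
\[
X_1=\partial_x+\tfrac y2\partial_s,\qquad X_2=\partial_y-\tfrac x2\partial_s,\qquad T=\partial_s=[X_2,X_1].
\]
We denote the dilations by $\delta_r(x,y,s)=(rx,ry,r^2s)$, the Carnot-Carath\'eodory distance by $d$ and its balls by $B_r(z)$. Put $B_r=B_r(0)$ and $\rho=d(0,\cdot)$. We write $Xu=(X_iu)$ and $X^2u=(X_jX_iu)$. A \emph{quadratic} means a polynomial of degree at most two, where $s$ has degree two. The space $C^{\alpha}$ is the H\"older space for $d$, and $u\in C^{2,\alpha}$ means $u,Xu,X^2u\in C^\alpha$.

By the Darboux theorem, there are finitely many charts of $M$, defined near $\overline{B_{2r_0}}\subset\He$, in which $\theta$ is the above contact form and such that the images of $B_{r_0}$ cover $M$. We use them to define $C^{\alpha}(M)$ and $C^{2,\alpha}(M)$. The balls $B_{r_0}$ and $B_{2r_0}$ give equivalent norms.

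Let $L=a^{ij}X_iX_j+b^iX_i-c$ have $C^\alpha$ coefficients, with $(a^{ij})$ uniformly positive definite. For $\Omega'\Subset\Omega$ and $w\in C^{2,\alpha}$, we have the Schauder estimate \cite{BB}
\begin{equation}\label{Schauder}
\|w\|_{C^{2,\alpha}(\Omega')}\leq C\left(\|Lw\|_{C^\alpha(\Omega)}+\|w\|_{L^\infty(\Omega)}\right).
\end{equation}
By Folland-Stein \cite{FS}, $\Delta-1:C^{2,\alpha}(M)\to C^\alpha(M)$ is an isomorphism. By \eqref{Schauder}, the maximum principle and the method of continuity, the same holds for any operator on $M$ which is locally of the form $L$ with $c>0$.

\begin{lma}\label{bootstrap}
Let $u\in C^{2,\alpha}_{\rm loc}$ solve $\Phi(z,u,Xu,(X^2u)^{\rm sym})=0$ in an open subset of $\He$, where $\Phi$ is smooth and its derivative in the last variable is positive definite. Then $u$ is smooth.
\end{lma}

\begin{proof}
Since $Xu$ and $Tu$ are locally bounded, $u$ is locally Lipschitz in the Euclidean sense. Let $Y$ be a right-invariant field. Its flow $\tau_h$ consists of left translations, which commute with $X_1,X_2$. Thus $(u\circ\tau_h-u)/h$ is locally bounded and solves a linear equation of the above type, with coefficients and right-hand side bounded in $C^\alpha_{\rm loc}$ uniformly in $h$. By \eqref{Schauder}, $Yu\in C^{2,\alpha}_{\rm loc}$. Differentiating the equation and repeating the argument, we obtain $Y_1\cdots Y_mu\in C^{2,\alpha}_{\rm loc}$ for all right-invariant $Y_1,\ldots,Y_m$. These fields span the tangent bundle.
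\end{proof}

\subsection{The deformed equation}
Fix a contact form $\theta$ with $R<0$. For $t\in[0,1]$ and a positive $f\in C^\infty(M)$, we consider
\begin{equation}\label{Et}
\Delta u+\tfrac12|\nabla u|^2-\tfrac12R=\sqrt{t^2|W|^2+f^2e^{2u}}.
\end{equation}
By \eqref{conformal}, this says that $\hat\theta=e^u\theta$ satisfies
\begin{equation}\label{Et-geom}
\hat R<0,\qquad \hat R^2-4t^2|\hat A|^2=4f^2.
\end{equation}
So \eqref{main-eq} is the case $t=1$, $4f^2=F$.

\section{Zeroth and first order estimates}\label{Sec-C1}

In this section, $u$ is a smooth solution of \eqref{Et}. All constants, including those implicit in $O(\cdot)$, depend only on $(M,J,\theta)$, $\min f$ and $\|f\|_{C^1}$. At a maximum point of $u$, the equation gives $fe^u\leq-R/2$. Hence
\begin{equation}\label{upper}
\max_Mu\leq C.
\end{equation}

Next we estimate the horizontal and the Reeb derivatives together, as is usual in sub-Riemannian geometry (see e.g. \cite{BG}). It will be important that the bound is linear in the oscillation.

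\begin{lma}\label{gradient}
Let $D=\max u-\min u$. Then $|\nabla u|+|u_0|\leq C(1+D)$.
\end{lma}

\begin{proof}
Write $\psi=fe^u$, which is bounded by \eqref{upper}. Let $\Theta$ be the right-hand side of \eqref{Et} and put $\zeta=t^2\overline W/\Theta$, so that $|\zeta|\leq1$. Define $a^{ij}$ by \eqref{ellipticity}, and set
\[
H(p)=\tfrac12|p|^2+\tfrac12\Re\big(\zeta(p_1-ip_2)^2\big)\geq0,\qquad b^i=\frac{\partial H}{\partial p_i}(\nabla u).
\]
We use the operator $\cL w=a^{ij}w_{ij}+b^iw_i$.

The number $\zeta W=\Theta-\psi^2/\Theta$ is real, and $\psi^2/\Theta\leq\psi$. Taking its real part and using \eqref{Et}, we get
\begin{equation}\label{real-part}
a^{ij}u_{ij}+H(\nabla u)=O(1).
\end{equation}
Taking its imaginary part, we get
\begin{equation}\label{im-part}
u_1b^2-u_2b^1=2\,\Im\big(\zeta(Zu)^2\big)=2\,\Im(\zeta Su)+O(1).
\end{equation}
Since $b^iu_i=2H(\nabla u)\geq0$, these two identities show that
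\begin{equation}\label{drift}
\cL u\geq-C,\qquad |b||\nabla u|\leq C(|\nabla^2u|+1).
\end{equation}

Covariant differentiation of \eqref{Et} gives
\[
a^{ij}u_{ijk}+b^iu_{ik}=O(1+|\nabla u|),\qquad a^{ij}u_{ij0}+b^iu_{i0}=O(1+|u_0|).
\]
By \eqref{commute}, the first equation yields
\[
\tfrac12\cL|\nabla u|^2=a^{ij}u_{ki}u_{kj}+(u_1b^2-u_2b^1)u_0+O\big(|\nabla u|(|\nabla u_0|+|\nabla u|+1)\big).
\]
The matrix $B_{ij}=u_{ki}u_{kj}$ has $SB=Su\,(\Delta u-iu_0)$. Therefore \eqref{im-part} implies
\[
\begin{split}
a^{ij}u_{ki}u_{kj}+(u_1b^2-u_2b^1)u_0
&=|\nabla^2u|^2-\Re\big(\zeta Su\,(\Delta u+iu_0)\big)+O(|u_0|)\\
&\geq\tfrac12|\nabla^2u|^2-C|u_0|,
\end{split}
\]
where we used $2|Su||\Delta u+iu_0|\leq|\nabla^2u|^2$, see \eqref{hess-norm}. Thus
\[
\cL|\nabla u|^2\geq|\nabla^2u|^2-C|\nabla u||\nabla u_0|-C(|\nabla u|^2+|u_0|+1).
\]
The second equation, together with \eqref{commute}, \eqref{drift} and $u_0^2\leq2|\nabla^2u|^2$, gives $\cL u_0=O(|\nabla^2u|+|\nabla u|+1)$. Hence
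\[
\cL u_0^2\geq|\nabla u_0|^2-C(|\nabla^2u|^2+|\nabla u|^2+1).
\]
Finally, \eqref{drift} gives $\cL(u-\min u)^2\geq|\nabla u|^2-CD$.

Choose first $\nu$ small and then $K$ large. The function
\[
Q=|\nabla u|^2+\nu u_0^2+K(u-\min u)^2
\]
then satisfies $\cL Q\geq\frac12|\nabla^2u|^2+|\nabla u|^2-C(1+D)$. At a maximum point of $Q$, we obtain $|\nabla u|^2+u_0^2\leq C(1+D)$. So $Q\leq C(1+D)^2$ on $M$.
\end{proof}

\begin{lma}\label{oscillation}
We have $\max u-\min u\leq C$, and hence $|\nabla u|+|u_0|\leq C$.
\end{lma}

\begin{proof}
Since $|Zu|^2=\frac12|\nabla u|^2$, \eqref{Et} and \eqref{upper} give $\Delta u-|Su|\leq C$. Suppose there are solutions $u^{(m)}$ with oscillation $D_m\to\infty$, and put $w_m=(u^{(m)}-\min u^{(m)})/D_m$. Then
\begin{equation}\label{supersol}
\Delta w_m-|Sw_m|\leq C/D_m.
\end{equation}
By Lemma \ref{gradient}, a subsequence converges uniformly to a function $w$ with minimum $0$ and maximum $1$. Let $E=\{w=0\}$. We follow the argument of Bony \cite{Bo}.

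Let $x_0\in E$, and let $h$ be smooth near $x_0$ with $h(x_0)=0$ and $h<0$ on $E\setminus\{x_0\}$. We claim that $\nabla h(x_0)=0$. Otherwise, for large $\lambda$, the function $v=e^{\lambda h}-1$ satisfies
\[
\Delta v-|Sv|\geq\lambda e^{\lambda h}\left(\tfrac12\lambda|\nabla h|^2-C_h\right)\geq c>0
\]
on a small closed ball $U$ about $x_0$. For small $\ve>0$, the function $w-\ve v$ is positive on $\partial U$ and vanishes at $x_0$. So for large $m$, $w_m-\ve v$ has an interior minimum in $U$. At that point $\Delta w_m-|Sw_m|\geq\ve c$, which contradicts \eqref{supersol}.

By the claim, every horizontal vector field is orthogonal to all exterior normals of $E$. By \cite[Th\'eor\`eme 2.1]{Bo}, $E$ is then invariant under the flows of such fields. Chow's theorem gives $E=M$, which is impossible.
\end{proof}

\section{A Liouville theorem on the Heisenberg group}\label{Sec-Liouville}

In this section, we work on $\He$ with the frame $e_i=X_i$, and study
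\begin{equation}\label{flat}
\Delta v=G(Sv),
\end{equation}
where $G:\C\to\R$ is convex and $1$-Lipschitz. A function $v=cs+w(x,y)$ solves \eqref{flat} if and only if $w$ solves the planar equation $\tr D^2w=G(SD^2w)$. This equation is concave, with ellipticity constants $\frac12$ and $\frac32$. By the Evans-Krylov theorem \cite[Theorem 6.6]{CC}, there are absolute constants $\gamma\in(0,1)$ and $C$ such that its viscosity solutions in the unit disc $\mathbb D_1$ satisfy
\begin{equation}\label{EK}
\|w\|_{C^{2,\gamma}(\mathbb D_{1/2})}\leq C\left(\|w\|_{L^\infty(\mathbb D_1)}+|G(0)|\right).
\end{equation}
From now on we fix $\alpha=\gamma/4$. By scaling \eqref{EK}, an entire planar solution with growth of order at most $2+\alpha$ is a quadratic. The main result of this section is the following.

\begin{thm}\label{Liouville}
Suppose that $G$ is smooth and convex, $|DG|<1$ everywhere, and $D^2G\to0$ at infinity. Let $v\in C^\infty(\He)$ solve \eqref{flat}. If $Tv$ is bounded and $|v|\leq C(1+\rho)^{2+\alpha}$, then $v$ is a quadratic.
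\end{thm}

\subsection{Interior gradient estimate}

\begin{lma}\label{local-grad}
Let $G$ be smooth and convex, with $|DG|\leq1$ and $G(0)=0$. If $v$ is a smooth solution of \eqref{flat} in $B_1$ with $|v|\leq1$, then $|\nabla v|+|Tv|\leq C$ in $B_{1/2}$, where $C$ is an absolute constant.
\end{lma}

\begin{proof}
The operator $L=\Delta-DG(Sv)\cdot S$ satisfies \eqref{ellipticity}. Differentiating \eqref{flat} gives $L(Tv)=0$ and $|L(X_kv)|\leq C|\nabla Tv|$. By convexity, $Lv=G(Sv)-DG(Sv)\cdot Sv\leq0$. Fix a cutoff $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. Then
\[
\begin{split}
L\big(\eta^4(Tv)^2\big)&\geq\tfrac12\eta^4|\nabla Tv|^2-C\eta^2(Tv)^2,\\
L\big(\eta^2|\nabla v|^2\big)&\geq\tfrac12\eta^2|\nabla^2v|^2-C\eta^2|\nabla v||\nabla Tv|-C|\nabla v|^2,\\
L(1-v)^2&\geq|\nabla v|^2.
\end{split}
\]
Recall that $(Tv)^2\leq2|\nabla^2v|^2$. Taking first $K_1$ and then $K_2$ large, we see that
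\[
Q=\eta^4(Tv)^2+K_1\eta^2|\nabla v|^2+K_2(1-v)^2
\]
satisfies $LQ\geq0$. Since $L(x^2)>0$, the weak maximum principle applies and gives $Q\leq4K_2$.
\end{proof}

\subsection{Boundedness of the Hessian}
In this subsection, $G$ and $v$ are as in Theorem \ref{Liouville}. Let $\cP$ be the set of quadratics which solve \eqref{flat}. For any quadratic $q$, the function $Sq$ is constant and
\begin{equation}\label{poly}
|Sq|\leq Cr^{-2}\sup_{B_r(z)}|q|.
\end{equation}
We will use an iteration in the manner of Caffarelli, see \cite[Chapter 8]{CC}.

\begin{lma}\label{improve}
There are constants $\mu\in(0,\frac12)$, $C_0$ and $\Lambda$ with the following property. Suppose that $p\in\cP$, $e>0$, $r>0$ and $z\in\He$ satisfy
\[
\sup_{B_r(z)}|v-p|\leq er^2,\qquad e+|Sp|\geq\Lambda.
\]
Then there is $p'\in\cP$ such that
\[
\sup_{B_{\mu r}(z)}|v-p'|\leq\mu^{\gamma/2}e\,(\mu r)^2,\qquad|Sp'-Sp|\leq C_0e.
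\]
\end{lma}

\begin{proof}
The constants $\mu$ and $C_0$ are absolute and will be fixed below. If no $\Lambda$ works, there are counterexamples $(p_m,e_m,r_m,z_m)$ with $e_m+|Sp_m|\to\infty$. Define
\[
v_m(z)=\frac{(v-p_m)(z_m\cdot\delta_{r_m}z)}{e_mr_m^2},\qquad
G_m(\xi)=\frac{G(Sp_m+e_m\xi)-G(Sp_m)}{e_m}.
\]
Then $\Delta v_m=G_m(Sv_m)$, and Lemma \ref{local-grad} applies. After passing to a subsequence, $G_m\to G_\infty$ and $v_m\to v_\infty$ locally uniformly, on $\C$ and $B_{1/2}$ respectively. The limit is a viscosity solution of $\Delta v_\infty=G_\infty(Sv_\infty)$. We may assume that one of two cases occurs.

\medskip
\noindent{\bf Case 1:} $e_m\to\infty$.
\medskip

Since $Tv$ is bounded and $Tp_m$ is constant, the oscillation of $Tv_m$ tends to zero. Hence $v_\infty=cs+w(x,y)$ in a fixed cylinder about the origin, where $|c|\leq C$ and $|w|\leq1$. Testing with functions of the form $cs+\vp(x,y)$ shows that $w$ is a viscosity solution of the planar equation. So \eqref{EK} applies to $w$.

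\medskip
\noindent{\bf Case 2:} $e_m$ is bounded and $|Sp_m|\to\infty$.
\medskip

Now $D^2G_m(\xi)=e_mD^2G(Sp_m+e_m\xi)\to0$ locally uniformly, so $G_\infty$ is linear. Thus $v_\infty$ solves $a^{ij}X_iX_jv_\infty=0$, with constant coefficients as in \eqref{ellipticity}. By Ishii \cite{Is}, it is a distribution solution. Up to a constant factor, this operator is carried to $\Delta$ by an automorphism of $\He$ lying in a fixed compact subset of $SL(2,\R)$. By hypoellipticity, $v_\infty$ is smooth, with absolute bounds on its derivatives near the origin.

\medskip

In both cases, there is a quadratic $q$ such that
\[
\Delta q=G_\infty(Sq),\qquad|Sq|\leq C_0,\qquad|v_\infty-q|\leq C_1\rho^{2+\gamma}\ \text{ on }B_{r_1},
\]
where $C_0,C_1$ and $r_1<\frac12$ are absolute. Fix $\mu<r_1$ with $C_1\mu^\gamma\leq\frac12\mu^{\gamma/2}$. Put
\[
q_m=q+\tfrac14\big(G_m(Sq)-\Delta q\big)(x^2+y^2).
\]
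Then $q_m\to q$, $Sq_m=Sq$ and $\Delta q_m=G_m(Sq_m)$. For large $m$, we have $|v_m-q_m|\leq\mu^{2+\gamma/2}$ on $B_\mu$. Scaling back produces the required $p'$, which is a contradiction.
\end{proof}

\begin{lma}\label{bounded-hess}
The function $Sv$ is bounded on $\He$.
\end{lma}

\begin{proof}
We first claim that for all $z$ and $r$, there is $p_{z,r}\in\cP$ with
\begin{equation}\label{Zygmund}
\sup_{B_r(z)}|v-p_{z,r}|\leq\Lambda r^2.
\end{equation}
For large $k$, start at the radius $\mu^{-k}r$ with the polynomial $\frac14G(0)(x^2+y^2)\in\cP$. By the growth assumption, Lemma \ref{improve} applies with $e^{(0)}=\max\{\Lambda,C_{z,r}\mu^{-k\alpha}\}$. Apply it $k$ times, with $e^{(l+1)}=\max\{\Lambda,\mu^{\gamma/2}e^{(l)}\}$. Since $\alpha<\gamma/2$, we have $e^{(k)}=\Lambda$ when $k$ is large. This proves the claim.

Put $C_2=C_0\Lambda/(1-\mu^{\gamma/2})$. We next claim that
\begin{equation}\label{freeze}
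|Sp_{z,r}|\geq\Lambda+C_2\quad\Longrightarrow\quad|Sv(z)-Sp_{z,r}|\leq C_2.
\end{equation}
Indeed, starting from $p_{z,r}$, apply Lemma \ref{improve} repeatedly with $e^{(l)}=\mu^{l\gamma/2}\Lambda$. The resulting polynomials $p_l$ satisfy $|Sp_l-Sp_{z,r}|\leq C_2$. Hence $|Sp_l|\geq\Lambda$, and the iteration never stops. Comparing $p_l$ with the Taylor polynomial of $v$ at $z$ by \eqref{poly}, we get $Sp_l\to Sv(z)$.

Using \eqref{freeze} at the origin, we see that $|Sp_{0,r}|$ is bounded independently of $r$. Given $z$, take $r>\rho(z)$, so that $B_r(z)\subset B_{2r}$. By \eqref{poly} and \eqref{Zygmund}, $|Sp_{z,r}|\leq K$ for a constant $K\geq\Lambda+C_2$ independent of $z$. For the same reason, the numbers $\sigma_l=|Sp_{z,2^{-l}r}|$ satisfy
\[
\sigma_{l+1}\leq\sigma_l+C\Lambda,\qquad|Sv(z)|\leq\limsup_{l\to\infty}\sigma_l+C\Lambda.
\]
If $\sigma_l\leq K$ for all $l$, then $|Sv(z)|\leq K+C\Lambda$. Otherwise, we apply \eqref{freeze} at the first $l$ with $\sigma_l>K$ and obtain $|Sv(z)|\leq K+C\Lambda+C_2$.
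\end{proof}

\subsection{Proof of Theorem \ref{Liouville}}
We can now use a Cordes estimate, as in \cite{DM}.

\begin{proof}[Proof of Theorem \ref{Liouville}]
By Lemma \ref{bounded-hess}, $|DG(Sv)|\leq\kappa$ for a constant $\kappa<1$. The bounded function $h=Tv$ satisfies $Lh=0$, where $L=\Delta-DG(Sv)\cdot S$.

Let $\vp\in C_c^\infty(\He)$ be real. After Fourier transform in $s$ with dual variable $\lambda$, the operator $-\Delta$ becomes the Landau Hamiltonian, which is bounded below by $|\lambda|$. Hence $\|T\vp\|_2\leq\|\Delta\vp\|_2$. By \eqref{Bochner} with $R=A=0$, it follows that $\|S\vp\|_2\leq\|\Delta\vp\|_2$. Together with \eqref{hess-norm}, this gives
\begin{equation}\label{Cordes}
\|\nabla^2\vp\|_2\leq\sqrt3\,\|\Delta\vp\|_2\leq\frac{\sqrt3}{1-\kappa}\|L\vp\|_2.
\end{equation}

For a cutoff $0\leq\eta\leq1$ with compact support, write
\[
I_1=\int\eta^4|\nabla^2h|^2,\qquad I_2=\int\eta^4|\nabla h|^4,\qquad\ve=\int\left(|\nabla^2\eta|^2+|\nabla\eta|^4\right).
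\]
Taking $\vp=\eta^2h$ in \eqref{Cordes} and using that $h$ is bounded, we obtain
\[
I_1\leq C\ve+C\int\eta^2|\nabla\eta|^2|\nabla h|^2\leq C\ve+C\sqrt{\ve I_2}.
\]
On the other hand,
\[
I_2=-\int h\,\mathrm{div}\big(\eta^4|\nabla h|^2\nabla h\big)\leq C\sqrt{I_1I_2}+C\ve^{1/4}I_2^{3/4},
\]
so $I_2\leq C(I_1+\ve)$. Combining the two inequalities, $I_2\leq C\ve$.

Let $\rho_0=((x^2+y^2)^2+s^2)^{1/4}$ and take $\eta=\chi(m^{-1}\log\rho_0)$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Since the homogeneous dimension of $\He$ is four, $\ve\leq C/m$. Letting $m\to\infty$ gives $\nabla h=0$, so $h$ is constant. Therefore $v=cs+w(x,y)$, and $w$ is a quadratic by \eqref{EK}.
\end{proof}

\section{Second order estimate}\label{Sec-C2}

In this section, we will return to $M$ and apply Theorem \ref{Liouville} to a blow-up limit.

\begin{thm}\label{C2alpha}
Let $u$ be a smooth solution of \eqref{Et} with $|u|+|\nabla u|+|Tu|\leq K$. Then $\|u\|_{C^{2,\alpha}(M)}\leq C$, where $C$ depends only on $K$, $(M,J,\theta)$, $\min f$ and $\|f\|_{C^1}$.
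\end{thm}

\begin{proof}
Suppose on the contrary that there are solutions $u_m$, with parameters $t_m$ and $f_m$, such that $N_m=\|u_m\|_{C^{2,\alpha}}\to\infty$. In this proof, $m$ only indexes the sequence. Comparing $X_jX_iu_m$ with a difference quotient of $X_iu_m$ of step $r$, we get $\sup|X^2u_m|\leq Cr^\alpha N_m+C/r$ for all small $r$. Hence
\begin{equation}\label{interpolation}
\sup|X^2u_m|=o(N_m).
\end{equation}
So, along a subsequence and in one fixed chart, there are distinct points $z_m,z_m'\in B_{r_0}$ such that
\[
|X^2u_m(z_m)-X^2u_m(z_m')|\geq c\lambda_m,\qquad\lambda_m=N_mr_m^\alpha,\quad r_m=d(z_m,z_m').
\]
By \eqref{interpolation}, $r_m\to0$. Let $p_m$ be the quadratic Taylor polynomial of $u_m$ at $z_m$, and define
\[
v_m(z)=\frac{(u_m-p_m)(z_m\cdot\delta_{r_m}z)}{\lambda_mr_m^2}.
\]
Then $v_m$, $Xv_m$ and $X^2v_m$ vanish at the origin. The $C^\alpha$ seminorm of $X^2v_m$ is uniformly bounded on balls which exhaust $\He$. So a subsequence converges locally uniformly, with two horizontal derivatives, to some $v\in C^{2,\alpha}_{\rm loc}(\He)$ satisfying
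\begin{equation}\label{nontrivial}
|v|\leq C\rho^{2+\alpha},\qquad X^2v(0)=0,\qquad X^2v\not\equiv0.
\end{equation}

We now determine the equation of $v$. In the chart, $e_i=E_i^kX_k$ for a smooth $SL(2,\R)$-valued function $E$. Let $\Delta_m$ and $S_m$ be the operators $\Delta$ and $S$ formed with the left-invariant frame $E_i^k(z_m)X_k$. Let $W_m$ and $\psi_m$ be the values of $W$ and $f_me^{u_m}$ at $z_m$, so that $C^{-1}\leq\psi_m\leq C$. Put
\[
g_m(\xi)=\sqrt{|\xi|^2+\psi_m^2},\qquad
G_m(\xi)=\frac{g_m(t_mW_m+t_m\lambda_m\xi)-g_m(t_mW_m)}{\lambda_m}.
\]
Subtract \eqref{Et} at $z_m$ from \eqref{Et} at $z_m\cdot\delta_{r_m}z$, with $z$ in a compact set. The right-hand side of \eqref{Et} is $1$-Lipschitz in $(W,fe^u)$. So the variation of the coefficients and of the lower order terms contributes at most $Cr_m(1+\sup|X^2u_m|)$, which is $o(\lambda_m)$. Therefore
\[
\Delta_mv_m=G_m(S_mv_m)+o(1).
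\]
Each $G_m$ is convex and $1$-Lipschitz with $G_m(0)=0$. We may assume that $G_m\to G$ locally uniformly, that $z_m$, $t_m$ and $\psi_m$ converge, and that $\lambda_m$ and $|t_mW_m|$ converge in $[0,\infty]$. After applying the automorphism of $\He$ determined by $\lim E(z_m)$, which preserves $T$ and \eqref{nontrivial}, we have $\Delta v=G(Sv)$. There are three cases.

\medskip
\noindent{\bf Case 1:} $\lambda_m\to\infty$.
\medskip

Since $|Tv_m|\leq2K/\lambda_m$, we have $Tv=0$. So $v$ is an entire planar solution, and it is a quadratic by \eqref{EK}.

\medskip
\noindent{\bf Case 2:} $\lambda_m\to0$, or $\lambda_m$ is bounded and $|t_mW_m|\to\infty$.
\medskip

Since $|D^2g_m|\leq1/g_m$, we have $D^2G_m\to0$ locally uniformly. So $G$ is linear, and $v$ solves a left-invariant homogeneous hypoelliptic equation. The interior estimates on $B_r$ bound its third horizontal derivatives on $B_{r/2}$ by $Cr^{\alpha-1}$. Letting $r\to\infty$, we see that $X^2v$ is constant.

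\medskip
\noindent{\bf Case 3:} $\lambda_m\to\lambda\in(0,\infty)$ and $t_mW_m$ is bounded.
\medskip

Now there are $a\in\C$, $t\in[0,1]$ and $\psi>0$ such that
\[
G(\xi)=\lambda^{-1}\left(\sqrt{|a+t\lambda\xi|^2+\psi^2}-\sqrt{|a|^2+\psi^2}\right).
\]
This function satisfies the assumptions of Theorem \ref{Liouville}. Moreover, $|Tv|\leq2K/\lambda$, and $v$ is smooth by Lemma \ref{bootstrap}. So $v$ is a quadratic.

\medskip

In all cases $X^2v$ is constant, which contradicts \eqref{nontrivial}.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{Sec-proof}

In this section, we will run the continuity method. Fix $\theta$ with $R<0$ and a positive $F\in C^\infty(M)$. Let $(E_t)$ denote the equation \eqref{Et} with
\[
f=f_t=\tfrac12\big(-(1-t)R+t\sqrt F\big).
\]

\begin{lma}\label{continuity}
Suppose there is a constant $C$ such that $\max u\geq-C$ for every $t\in[0,1]$ and every smooth solution $u$ of $(E_t)$. Then \eqref{main-eq} has a solution.
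\end{lma}

\begin{proof}
Consider the set of $t\in[0,1]$ for which $(E_t)$ has a solution in $C^{2,\alpha}(M)$. Such solutions are smooth by Lemma \ref{bootstrap}. The set contains $0$, since $u=0$ solves $(E_0)$. In the notation of Lemma \ref{gradient}, the linearized operator is $\cL-\psi^2/\Theta$. It is an isomorphism from $C^{2,\alpha}(M)$ to $C^\alpha(M)$, so the set is open. By the assumption, \eqref{upper} and Lemma \ref{oscillation}, the quantity $|u|+|\nabla u|+|Tu|$ is bounded independently of $t$. Theorem \ref{C2alpha} then shows that the set is closed. Hence it contains $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The implications $(2)\Rightarrow(3)\Rightarrow(1)$ are clear. Assume (1), and take $\theta$ to be admissible. Let $u$ solve $(E_t)$. At a minimum point of $u$, we have $\nabla u=0$ and $|Su|\leq\frac12\Delta u$. There the equation gives
\[
\Delta u-\tfrac12R\leq\tfrac12\Delta u+|A|+f_te^u,
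\]
and so $f_te^u\geq-\frac12R-|A|>0$. Thus $u\geq-C$, and Lemma \ref{continuity} provides a solution.

For uniqueness, suppose that $\theta$ and $e^u\theta$ both solve \eqref{main-eq}, and put $f=\frac12\sqrt F$. At a maximum point of $u$, we have $\nabla u=0$ and $|Su|\leq-\frac12\Delta u$. Hence
\[
\Delta u+\sqrt{|A|^2+f^2}=\sqrt{|Su-iA|^2+f^2e^{2u}}\geq\sqrt{|A|^2+f^2e^{2u}}+\tfrac12\Delta u.
\]
Since $\Delta u\leq0$ there, we get $\max u\leq0$. Exchanging the two contact forms gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since the CR Yamabe constant is negative, so is the first eigenvalue of $-4\Delta+R$. Multiplying the contact form by the square of a positive first eigenfunction, we obtain a contact form $\theta$ with $R<0$.

Let $\overline{Q'}>0$ be the total $Q'$-curvature. Let $u$ solve $(E_t)$ and put $\hat\theta=e^u\theta$. By \eqref{Et-geom} and Lemma \ref{Qprime},
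\[
4\int_Mf_t^2e^{2u}\,\theta\wedge d\theta
=\int_M\big(\hat R^2-4t^2|\hat A|^2\big)\,\hat\theta\wedge d\hat\theta
\geq\I(\hat\theta)\geq\overline{Q'}.
\]
Hence $\max u\geq-C$. By Lemma \ref{continuity}, \eqref{main-eq} has a solution with $F=1$, which is condition (3) of Theorem \ref{main1}.
\end{proof}

\end{document}
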